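\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\n}{\mathbf{n}}

\begin{document}

\title[Properly immersed minimal hypersurfaces]{Properly immersed minimal hypersurfaces\\ in complete Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete Riemannian manifold of dimension between three and seven contains a smooth, properly immersed minimal hypersurface. Nothing is assumed about curvature, topology, volume or the geometry at infinity. More precisely, either there is a properly embedded minimal hypersurface which is stable or has finite volume, or every compact minimal hypersurface with boundary can be approximated by complete, non-compact, proper ones. In an asymptotically conical end this approximation property holds in every dimension, for an arbitrary link.
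\end{abstract}

\maketitle

\section{Introduction}

A closed Riemannian manifold of dimension $3\le n+1\le 7$ always contains a closed minimal hypersurface. This theorem of Almgren, Pitts \cite{Pit81} and Schoen--Simon \cite{SS81} grew out of the min-max construction of closed geodesics. A complete non-compact manifold may have no closed minimal hypersurface at all, and one looks instead for \emph{proper} ones. For curves in a complete plane the existence problem was posed by Cohn-Vossen and solved by Bangert \cite{Ban81}, who found a properly embedded geodesic line in every such plane. Carlotto and De Lellis \cite{CDL19} constructed such lines by min-max, with control on the index and on the asymptotics, in asymptotically conical surfaces of non-negative curvature. They proposed, as the next step, to construct complete non-compact minimal hypersurfaces.

In higher dimension, variational methods meet a real obstruction. An asymptotically conical three-manifold whose link is a round sphere of curvature greater than one contains no unbounded complete minimal surface of finite index (see \cite{CEV17} and the discussion in \cite{CK18}). Solutions of compact problems with bounded index therefore drift off to infinity. Chodosh and Ketover \cite{CK18} point out that, even for a complete metric of infinite volume on $\R^3$, it was not known whether an unbounded minimal surface of any topology exists. Our main result is an existence theorem with no hypothesis on the metric other than completeness.

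\begin{thm}\label{thm:main}
Every complete Riemannian manifold of dimension $3\le n+1\le 7$ contains a smooth, complete, properly immersed minimal hypersurface without boundary.
\end{thm}

In particular, such a manifold contains a non-compact proper minimal hypersurface as soon as it contains no closed one.

To state a more precise result, let $D$ be a compact, connected, two-sided, immersed minimal hypersurface with $\partial D\neq\emptyset$. We say that $D$ \emph{can be approximated by proper hypersurfaces} if the following holds. For every compact $D'\subset D\setminus\partial D$, every $q\in D'$, $k\in\mathbb N$ and $\varepsilon>0$, some connected, non-compact, properly immersed minimal hypersurface without boundary contains the normal graph over $D'$ of a function which has $C^k$ norm less than $\varepsilon$ and vanishes to first order at $q$.

\begin{thm}\label{thm:alternative}
Let $(M,g)$ be complete and connected, of dimension $3\le n+1\le 7$. Then at least one of the following holds.
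\begin{enumerate}[(a)]
\item $M$ contains a properly embedded minimal hypersurface of finite volume.
\item $M$ contains a properly embedded, two-sided, stable minimal hypersurface.
\item Every $D$ as above can be approximated by proper hypersurfaces. In particular, every hyperplane at every point of $M$ is tangent to a non-compact, properly immersed minimal hypersurface.
\end{enumerate}
\end{thm}

Theorem \ref{thm:main} follows at once. In the setting of \cite{CDL19} the restriction on the dimension can be dropped. By a \emph{mean-convex end} we mean a non-empty open set $W\subset M$ with a smooth proper function $f:W\to(0,\infty)$ without critical points, such that $\{f\ge1\}$ is closed in $M$ and the trace of $\nabla^2f$ on $\ker df$ is positive. An \emph{asymptotically conical} end is one on which the metric approaches a cone metric $dr^2+r^2g_L$, in the scale-invariant $C^1$ sense, for some closed Riemannian manifold $(L,g_L)$. It is mean-convex, with $f=r-r_0$ and $r_0$ large.

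\begin{thm}\label{thm:conical}
Let $(M,g)$ be complete, of any dimension $n+1\ge3$, and let $W$ be a mean-convex end. Then every $D$ as above with $\partial D\subset W$ can be approximated by proper hypersurfaces. In particular, every asymptotically conical manifold of dimension at least three contains uncountably many geometrically distinct, complete, non-compact, properly immersed minimal hypersurfaces.
\end{thm}

\begin{rmk}
The hypersurfaces in Theorem \ref{thm:alternative}(c) and in Theorem \ref{thm:conical} are only immersed, and we do not control their topology, index or area growth. In these respects the conclusion is weaker than those of \cite{Ban81,CDL19,CK18}. We do not know whether Theorem \ref{thm:main} holds with \emph{embedded} in place of \emph{immersed}.
\end{rmk}

Let us place these results in context. The earlier existence theorems known to us produce embedded hypersurfaces, under assumptions on the ambient manifold. Hypersurfaces of finite volume were obtained in the presence of a mean-concave domain or of ends of small area \cite{Gro14,Mon16,CL20,Son23,Str23}. Gromov \cite{Gro14} and Song \cite{Son23} showed that, if there is no such hypersurface, then every compact domain has a possibly singular mean-convex foliation. This leaves open the existence problem in that case. Chodosh--Ketover \cite{CK18} and Mazet--Rosenberg \cite{MR22} used degree theory to find minimal planes in asymptotically flat three-manifolds without closed minimal surfaces, and \cite{CK18} also treats metrics asymptotic to a cone over a round two-sphere. These arguments rely on curvature estimates for minimal discs, which are special to dimension three.

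Our method is not variational. It borrows from the theory of minimal surfaces in $\R^3$, where one pushes the boundary of a surface outwards along small tangent discs and then iterates \cite{Nad96,AFL21}, and where hulls of compact sets are described by such discs \cite{DF16}. The complex-analytic tools used there are not available for hypersurfaces. We replace them with catenoidal necks, which bend a sheet in the same way as in doubling constructions \cite{KY10}. The linear analysis on one neck follows \cite{MP01,FP00}; for a recent use of such necks in an infinite construction see \cite{AM26}.

The proof has two parts. In Section \ref{sec:necks} we show that a closed hypersurface with non-zero mean curvature can be held in equilibrium by many tiny necks, each leading to another closed hypersurface tangent to it. The new hypersurfaces are free to move and to cross one another, so there is no balancing condition. In the process, the failure of minimality is handed over to them. In Section \ref{sec:proper} we study the set of points from which this failure can be moved into a given open set. If it can be moved to infinity, we obtain a proper minimal hypersurface, and Theorem \ref{thm:conical} follows.

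The second part, in Section \ref{sec:general}, deals with the set of points at which this process is blocked. No compact minimal hypersurface can meet that set unless its boundary does. This makes it a barrier for the Plateau problem, and leads to the alternatives (a) and (b). The scheme of this part is modelled on Gromov's dichotomy, and it is the only place where we need $n+1\le7$.

\section{Setting and recollections}\label{sec:setup}

\subsection{Hypersurfaces and their deformations}

Throughout, $(M,g)$ is a smooth connected Riemannian manifold of dimension $n+1\ge3$. Unless it is said to be embedded, a \emph{hypersurface} is a two-sided immersion of a connected $n$-manifold. We say that a subset of a hypersurface lies in $U\subset M$ if its image does. A \emph{plane} is a pair $\xi=(x,P)$, where $P\subset T_xM$ is a hyperplane.

If $\nu$ is a unit normal of $S$, the mean curvature vector is $H\nu$. We write $H(u)$ for the mean curvature of the normal graph $\exp(u\nu)$. Its linearization at $u=0$ is the Jacobi operator $J=\Delta+|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu)$, whether or not $S$ is minimal.

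Fix $\alpha\in(0,1)$. We write $\|u\|_{k;s}$ for the $C^{k,\alpha}$ norm of $u$ after lengths have been divided by $s$. Given a positive function $r$, the norm of $C^{k,\alpha}_\delta$ is $\sup r^{-\delta}\|u\|_{k;r}$, where the inner norm is taken on balls of radius comparable to $r$. On a closed hypersurface we also set
\[
\|f\|_-=\sup\Big\{\int f\varphi\ :\ \|\varphi\|_{W^{1,1}}\le1\Big\}.
\]

\begin{lem}\label{lem:linear}
Let $S$ be a closed hypersurface, $q\in S$, and let $O\subset S\setminus\{q\}$ be non-empty and open. There are a finite-dimensional space $\K\subset C^\infty_c(O)$ and linear operators $R,\kappa$, defined on $L^p(S)$ for all $p>n$, such that
\[
JRf=f+\kappa f,\qquad \kappa f\in\K,\qquad Rf\text{ vanishes to first order at }q,
\]
and
\begin{equation}\label{eq:R}
\|Rf\|_{W^{2,p}}\le C\|f\|_{L^p},\qquad \|Rf\|_{C^1}+\|\kappa f\|\le C\|f\|_-^{1-n/p}\|f\|_{L^p}^{n/p}.
\end{equation}
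If $r$ is the distance from $q$, then $(R,\kappa)$ is bounded from $C^{0,\alpha}_{-1/2}$ to $C^{2,\alpha}_{3/2}\times\K$. Finally, every $1$-jet at $q$ is attained by a smooth $u$ with $Ju\in\K$.
\end{lem}

\begin{proof}
Consider the map $(u,k)\mapsto(Ju-k,j^1_qu)$ from $W^{2,p}\times C_c^\infty(O)$ to $L^p\times\R^{n+1}$. Its image contains a closed subspace of finite codimension. If $(\varphi,c)\in L^{p'}\times\R^{n+1}$ annihilates the image, then $\varphi=0$ on $O$ and $J\varphi=0$ on the connected set $S\setminus\{q\}$. Unique continuation gives $\varphi=0$, and then $c=0$. So the map is onto.

Choose preimages of a basis of $\ker J\times\R^{n+1}$. They are smooth, and we let $\K$ be spanned by their second components. Let $\Pi$ be the $L^2$ projection onto $\ker J$ and $\mathcal G$ the Green operator, so that $J\mathcal Gf=f-\Pi f$. If $(u,k)$ is the chosen preimage of $(\Pi f,-j^1_q\mathcal Gf)$, set $Rf=\mathcal Gf+u$ and $\kappa f=k$. The bounds \eqref{eq:R} follow by interpolation from
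\[
\|\mathcal Gf\|_{W^{2,p}}\le C\|f\|_{L^p},\qquad \|\mathcal Gf\|_{W^{1,p}}+\|\Pi f\|\le C\|f\|_-.
\]
If $|f|\le r^{-1/2}$, then $f\in L^p$ for $p<2n$, and potential estimates give $Rf\in C^{1,1/2}$. Hence $|Rf|\le Cr^{3/2}$, and Schauder estimates give the weighted bound.
\end{proof}

\begin{lem}\label{lem:deform}
In the situation of Lemma \ref{lem:linear}, suppose that $q\notin\spt H$. For $\xi$ close to the tangent plane of $S$ at $q$ there is a deformation $S^\xi$ of $S$, depending smoothly on $\xi$, whose tangent plane at $q$ is $\xi$ and whose mean curvature belongs to $H+\K$. The same holds, with smooth dependence, if $g$ varies in a smooth family of metrics.
\end{lem}

\begin{proof}
Consider the map which sends $(u,k,q')$ to the pair formed by $H(u)-H-k$ and the tangent plane of the graph of $u$ at $q'$. By Lemma \ref{lem:linear} it is a submersion at $(0,0,q)$. Apply the implicit function theorem, and then reparametrize near $q$ so that $q'=q$.
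\end{proof}

\begin{lem}\label{lem:disc}
Every plane is tangent to arbitrarily small minimal discs. If $f$ is smooth, $df(x)\ne0$, and $\nabla^2f(x)$ has positive trace on $\ker df(x)$, then there are arbitrarily small minimal discs through $x$ with boundary in $\{f>f(x)\}$.
\end{lem}

\begin{proof}
Use normal coordinates $(y,z)$ at $x$, and let $h(y)$ be a harmonic quadratic form. After dilation by $1/\rho$, the metric is Euclidean up to $O(\rho^2)$, and the graph of $h$ has mean curvature $O(\rho^2)$. The Laplacian on the unit ball has a right inverse with values vanishing to first order at $0$. So the implicit function theorem gives a minimal graph $z=h(y)+O(\rho^3)$ over $\{|y|\le\rho\}$, tangent to $\{z=0\}$ at $x$. This proves the first claim.

For the second, choose the coordinates so that $\{f>f(x)\}$ is locally $\{z>h_0(y)+O(|y|^3)\}$, with $h_0$ quadratic. Then $\Delta h_0<0$, and we take $h=h_0+c|y|^2$, where $c>0$ makes $h$ harmonic.
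\end{proof}

We shall close up a compact hypersurface $D$ with $\partial D\ne\emptyset$ by \emph{doubling} it. Glue two copies of $D$ along the boundary. In a tubular neighbourhood of $\partial D$, the result is the product of $\partial D$ with a planar ray traversed twice. Replace this by an immersed curve which comes in along the ray, makes a small loop, and returns along the ray. We obtain a closed hypersurface which consists of two copies of $D$ outside an arbitrarily small neighbourhood of $\partial D$.

\subsection{The catenoid}

Write points of $\R^{n+1}$ as $(Y,Z)$, and set $r=|Y|$. The catenoid with waist $a>0$ is
\[
Z=\pm\phi_a(r),\qquad \phi_a(r)=a\int_1^{r/a}(s^{2n-2}-1)^{-1/2}\,ds .
\]
For $r\ge2a$ we have $\phi_a'(r)=a^{n-1}r^{1-n}\big(1+O((a/r)^{2n-2})\big)$, with similar expansions for higher derivatives. Every non-horizontal hyperplane is parallel to a tangent plane of the catenoid.

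\begin{lem}\label{lem:catenoid}
The Jacobi operator $J_a:C^{2,\alpha}_{3/2}\to C^{0,\alpha}_{-1/2}$ of the catenoid has a right inverse $R_a$ whose norm does not depend on $a$.
\end{lem}

\begin{proof}
By scaling we take $a=1$. The indicial roots at infinity are integers. By the Fredholm theory in weighted spaces \cite{LM85} (see \cite{MP01,FP00} for this operator), it suffices to show that a Jacobi field which is $O(r^{1/2-n})$ vanishes. Expand it in spherical harmonics.

In degree $0$ the solutions behave on an end like $1$ and $r^{2-n}$, or like $1$ and $\log r$ if $n=2$. In degree $1$ they behave like $r$ and $r^{1-n}$. So these components vanish. Horizontal translations show that $r^{1-n}$ is a positive solution of the equation of degree $1$. It is thus a strict supersolution in each degree at least $2$. The quotient of such a component by $r^{1-n}$ tends to zero on both ends, so it vanishes by the maximum principle.
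\end{proof}

We choose $R_1$ for the H\"older exponent $\alpha/2$. By Schauder estimates it is then bounded for the exponent $\alpha$ as well.

Fix a smooth $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1/2]$ and has support in $[0,1)$. On $\R^n\setminus\{0\}$ set
\[
\psi(Y)=\chi(r)\int_r^1s^{1-n}\,ds,\qquad \zeta=\Delta\psi .
\]
Then $\zeta$ extends to a smooth function supported in $\{1/2\le r<1\}$. Its integral is $\omega:=|\mathbb S^{n-1}|$, by the divergence theorem.

\section{Attaching catenoidal necks}\label{sec:necks}

In this section we fix open sets $V\subset U\subset M$.

\begin{defi}
A \emph{$(U,V)$-hypersurface} is a closed hypersurface in $U$ which meets $V$, and for which $\spt H$ lies in $V$. A plane is \emph{reachable} if it is tangent to a $(U,V)$-hypersurface at a point outside $\spt H$.
\end{defi}

Reachable planes form an open set, by Lemma \ref{lem:deform} applied with $O$ lying in $V$. The following gluing theorem is the analytic core of the paper.

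\begin{prop}\label{prop:glue}
Let $S$ be a closed hypersurface in $M$, let $O\subset S$ be a non-empty open set containing $\spt H$, and let $q\in S\setminus\overline O$. Suppose that the tangent planes of $S$ at all points of $\overline O$ are reachable. Then for all $k$ and $\varepsilon>0$ there is a closed hypersurface $S'$ with the following properties.
\begin{enumerate}[(i)]
\item $S'$ contains the normal graph over $S\setminus O$ of a function which has $C^k$ norm less than $\varepsilon$ and vanishes to first order at $q$.
\item The complement of this graph in $S'$ lies in $U$ and meets $V$. It contains the support of the mean curvature of $S'$, and this support lies in $V$.
\end{enumerate}
\end{prop}

By Lemma \ref{lem:deform} and compactness, there are finitely many families $\Gamma^\xi$ of $(U,V)$-hypersurfaces with the following property. For each $p\in\overline O$, one of the families is defined for all $\xi$ within a fixed distance of the tangent plane of $S$ at $p$. The hypersurface $\Gamma^\xi$ is tangent to $\xi$ at a marked point. Its mean curvature is supported in a fixed non-empty open set $A$, whose closure lies in $V$ and avoids the marked point.

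We choose the parameter domains small. Lemma \ref{lem:linear} and a Neumann series then give right inverses $R_\Gamma:C^{0,\alpha}_{-1/2}\to C^{2,\alpha}_{3/2}$ for the Jacobi operators of the $\Gamma^\xi$, modulo a fixed finite-dimensional space $\K_\Gamma\subset C_c^\infty(A)$. They are uniformly bounded and depend continuously on $\xi$. Here and below, smallness conditions are imposed for both H\"older exponents $\alpha$ and $\alpha/2$.

We first describe one neck. Let $p\in\overline O$, and fix for it one family as above. Choose either unit normal of $S$. Let $(y,z)$ be Fermi coordinates, where $y$ is a normal coordinate on $S$ centred at $p$. Set
\[
\gamma=\frac1{4n}.
\]

\begin{lem}\label{lem:neck}
Given $\Lambda\ge1$, the following holds for all sufficiently small $\ell>0$, uniformly in $p$. Let $t\in[1,\Lambda]$, and let $v$ be a function on $\{|y|\le2\ell\}$ with
\begin{equation}\label{eq:v}
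\|v\|_{C^1}\le\ell^{1-\gamma},\qquad\|\nabla^2v\|_{0;\ell}\le\ell^{-\gamma}.
\end{equation}
Then there is a $C^{2,\alpha}$ hypersurface $N$ in $U$, diffeomorphic to $\Gamma^\xi$ minus an open ball, with the following properties.
\begin{enumerate}[(i)]
\item A collar of $\partial N$ is a graph over $\{\ell/2\le|y|\le\ell\}$, and it agrees with the graph of $v$ near $|y|=\ell$. Its mean curvature is
\[
H(v)+t\zeta(y/\ell)+e,
\]
where $e$, extended by zero, satisfies $\|e\|_{0;\ell}\le1$.
\item The part of $N$ corresponding to $\overline A$ lies in $V$. If $H(v)=0$ on $\{|y|\le\ell/2\}$, then outside the collar the mean curvature of $N$ is smooth and supported in $A$.
\item The function $e\in C^0$ depends continuously on $(v,t)\in C^2\times\R$.
\end{enumerate}
\end{lem}

\begin{proof}
Constants may depend on $\Lambda$, and $o(1)$ refers to $\ell\to0$.

\smallskip
\textbf{Step 1: an approximate solution.} Set
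\[
a=(t\ell^n)^{1/(n-1)},\qquad\lambda=|\log\ell|,\qquad h=\phi_a(\ell)+\phi_a(\sqrt\ell),
\]
\[
u^-=\chi(r/\ell)\big(\phi_a(\ell)-\phi_a(r)\big),\qquad u^+=\chi(r/\sqrt\ell)\big(\phi_a(r)-\phi_a(\sqrt\ell)\big).
\]
The \emph{lower half} $\{Z=u^-,\ a\le r\le\ell\}$ and the \emph{upper half} $\{Z=h+u^+,\ r\ge a\}$ form a smooth model hypersurface in $\R^{n+1}$. It is a catenoid with waist $a$ where the cutoffs equal $1$. We have $h\le Ca\lambda$, and $\|u^\pm\|_{2;r}\le Ca\lambda$ for $r\ge2a$.

The Gram--Schmidt process gives an affine map
\[
\Psi(Y,Z)=\big(BY,\ v(0)+\nabla v(0)\cdot BY\big)+Z\m,\qquad |B-I|+|\m-\partial_z|\le C\ell^{1-\gamma},
\]
such that $\Psi^*g$ is Euclidean at the origin. Let $\xi$ be the plane $d\Psi(\R^n\times\{0\})$ at the point $\Psi(0,h)$, and let $\Gamma=\Gamma^\xi$. Near its marked point, $\Gamma$ is parametrized by
\[
X^+(Y)=\Psi(Y,h+\sigma(Y)),
\]
where $\sigma$ vanishes to first order at $0$ and has uniformly bounded derivatives. Put $\m^+=\m$. On the lower half put
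\[
y(Y)=Y+\chi(4r/\ell)(B-I)Y,\qquad X^-(Y)=\big(y(Y),v(y(Y))\big),
\]
\[
\m^-=\partial_z+\chi(4r/\ell)(\m-\partial_z).
\]
Thus $y(Y)=Y$ and $\m^-=\partial_z$ for $r\ge\ell/4$. We record the following consequence of \eqref{eq:v}.
\begin{itemize}
\item[$(*)$] Use the coordinates $(Y,Z)$ given by $\Psi$, and dilate a region of scale $r$ to unit size. Then $X^\pm$ and $\m^\pm$ differ in $C^{2,\alpha}$ by $O(\ell^{-\gamma}r)$ from a horizontal plane and from $\partial_Z$. The metric differs from the Euclidean one by $O(r+a\lambda)$ in every $C^k$.
\end{itemize}

Define an immersion $\Phi$ as $X^\pm+u^\pm\m^\pm$ for $r\ge4a$, and as the image of the model under $\Psi$ for $r\le2a$. In between, interpolate with a cutoff at scale $a$. On the upper half, $\Phi$ agrees with $\Gamma$ for $r\ge\sqrt\ell$, and we continue it by the rest of $\Gamma$. We extend $r$ there as a function comparable to the distance from the marked point.

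Call the resulting domain $N$, and let $N'$ be $N$ minus the part $r>\ell/2$ of the lower half. We orient $N$ by the normal which points upwards on the lower half, and orient $\Gamma$ accordingly.

\smallskip
\textbf{Step 2: the error.} Let $\theta$ be a cutoff at scale $a$ which is $0$ for $r\le2a$ and $1$ for $r\ge4a$. Define $H_*$ as $\theta\cdot H(v)\circ y$ on the lower half, and as the mean curvature of $\Gamma$ elsewhere. The latter vanishes near the marked point. Let $H_0^\pm$ be the Euclidean mean curvature of the two halves of the model. We claim that, on both halves and for $r\le\sqrt\ell$,
\begin{equation}\label{eq:error}
\|H(\Phi)-H_*-H_0^\pm\|_{0;r}\le C\ell^{-\gamma}\lambda\,a/r .
\end{equation}

For $r\le a\lambda$ the model is a catenoid. By $(*)$ and \eqref{eq:v}, both $H(\Phi)$ and $H_*$ are $O(\ell^{-\gamma})$, and \eqref{eq:error} follows.

For $r\ge a\lambda$, dilate to unit size. The mean curvature of $X+u\m$ is a smooth function $\mathcal H(u,d)$ of $u$ and of the data $d=(X,\m,g)$. If $d_0$ denotes the flat data, then $\mathcal H(0,d_0)=0$. Hence, for bounded $u$,
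\[
\|\mathcal H(u,d)-\mathcal H(0,d)-\mathcal H(u,d_0)\|\le C\|u\|\,\|d-d_0\| .
\]
Here $\|u\|\le Ca\lambda/r\le C$ and $\|d-d_0\|\le C\ell^{-\gamma}r$. Scaling back gives \eqref{eq:error}.

On $N'$ we have $H_0^-=0$. The function $H_0^+$ is supported in $\sqrt\ell/2\le r\le\sqrt\ell$, where its norm is at most $Ca^{n-1}\ell^{-n/2}\le C\ell$. So $\mathcal E=H(\Phi)-H_*$ satisfies
\begin{equation}\label{eq:E}
\|\mathcal E\|_{C^{0,\alpha}_{-1/2}(N')}\le C\big(\ell^{-\gamma}\lambda a^{1/2}+\ell^{5/4}\big)\le C\ell^{1/2+\gamma},
\end{equation}
because $\frac1{2(n-1)}>2\gamma$.

On the collar $N\setminus N'$ we have $\|u^--t\ell^2\psi(\cdot/\ell)\|_{2;\ell}=o(\ell^2)$. The right-hand side of \eqref{eq:error} is $o(1)$ there, and so
\begin{equation}\label{eq:collar}
\|H(\Phi)-H(v)-t\zeta(\cdot/\ell)\|_{0;\ell}=o(1)\qquad\text{on }N\setminus N'.
\end{equation}

\smallskip
\textbf{Step 3: the linearized problem.} Choose a vector field $\n$ along $\Phi$ as follows. It equals $\partial_z$ on the collar. It equals the unit normal of $\Gamma$ for $r\ge\sqrt\ell$. For $r\le\sqrt\ell$ it is $o(1)$-close to the unit normal of the catenoid in the norms $\|\cdot\|_{2;r}$. This is possible because the catenoid is almost horizontal for $r\gg a$.

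Let $L$ be the linearization at $0$ of $w\mapsto H(\exp_\Phi(w\n))$. We identify the neck with the catenoid and with $\Gamma$ by means of the coordinate $Y$. As operators from $C^{2,\alpha}_{3/2}$ to $C^{0,\alpha}_{-1/2}$, by $(*)$ we have
\begin{itemize}
\item $L=J_a+o(1)$ on the part $r\le\ell^{1/4}$ of $N'$;
\item $L=J_\Gamma+o(1)$ on the part $r\ge\ell^{3/4}$, where $a\lambda/r=o(1)$.
\end{itemize}

Given $f\in C^{0,\alpha}_{-1/2}(N')$, extend it to the collar by reflection and a cutoff. Write $f=f_1+f_2$ with $f_1=\chi(r/\sqrt\ell)f$. Choose two cutoffs. The function $\beta_1$ equals $1$ on $N'\cap\{r\le\sqrt\ell\}$, and vanishes for $r\ge\ell^{1/4}$ and near $\partial N$. The function $\beta_2$ equals $1$ for $r\ge\sqrt\ell/2$, and vanishes for $r\le\ell^{3/4}$. Taking them to depend on $\log r/\lambda$ on $N'$, we can arrange that $r^j|\nabla^j\beta_i|\le C/\lambda$ there for $1\le j\le3$. Then
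\[
w=\beta_1R_af_1+\beta_2R_\Gamma f_2
\]
satisfies $Lw=f+k$ on $N'$, for some $k\in\K_\Gamma$, up to an error of norm $o(1)\|f\|$. A Neumann series gives uniformly bounded linear maps $\mathcal R$ and $\mathcal S$ such that
\[
L\mathcal Rf=f+\mathcal Sf\ \text{ on }N',\qquad \mathcal Sf\in\K_\Gamma,\qquad \mathcal Rf=0\ \text{ near }\partial N .
\]

\smallskip
\textbf{Step 4: the nonlinear problem.} Write $H(\exp_\Phi(w\n))=H(\Phi)+Lw+\mathcal Q(w)$. At scale $r$, the relative size of $w$ is at most $r^{1/2}\|w\|_{C^{2,\alpha}_{3/2}}$. Hence, on a ball of fixed small radius in $C^{2,\alpha}_{3/2}$,
\[
\|\mathcal Q(w_1)-\mathcal Q(w_2)\|_{C^{0,\alpha}_{-1/2}}\le C(\|w_1\|+\|w_2\|)\,\|w_1-w_2\| .
\]
By \eqref{eq:E}, the map $w\mapsto-\mathcal R(\mathcal E+\mathcal Q(w))$ is a contraction of a ball of fixed radius. Its fixed point satisfies $\|w\|_{C^{2,\alpha}_{3/2}}\le C\ell^{1/2+\gamma}$.

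We immerse $N$ by $\exp_\Phi(w\n)$. On $N'$ the mean curvature belongs to $H_*+\K_\Gamma$, which gives (ii). The collar is the graph of $v+u^-+w$, and there $\|w\|_{2;\ell}\le C\ell^{2+\gamma}$. Together with \eqref{eq:collar}, this gives $\|e\|_{0;\ell}=o(1)$. Moreover $e$ vanishes at $r=\ell/2$ and near $r=\ell$. This proves (i).

For (iii), fix $\ell$ and let $(v_j,t_j)\to(v,t)$ in $C^2\times\R$, subject to \eqref{eq:v}. Identify the domains by diffeomorphisms converging smoothly to the identity. The data and the fixed points $w_j$ are bounded in the H\"older spaces of exponent $\alpha$. So they converge along a subsequence in those of exponent $\alpha/2$. All operators used above are continuous for that exponent. Therefore any limit of the $w_j$ is a fixed point of the limit problem in the same ball. By uniqueness it is $w$, and $e_j\to e$ in $C^0$.
\end{proof}

We now attach many necks. Each small cell of $S$ receives one neck on either side, and the difference of their fluxes compensates for the mean curvature in that cell.

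\begin{proof}[Proof of Proposition \ref{prop:glue}]
Let $R,\kappa,\K$ be given by Lemma \ref{lem:linear} for $(S,q,O)$. Fix a non-empty compact set $O_0\subset O$ containing $\spt H$ and the supports of the elements of $\K$.

Let $\{x_j\}$ be a maximal $10\ell$-separated subset of $O_0$. Choose disjoint measurable cells $\Omega_j$ which cover $O_0$ and satisfy $B_{5\ell}(x_j)\subset\Omega_j\subset B_{10\ell}(x_j)$. For small $\ell$ they lie in a fixed compact subset of $O$. In each cell choose two disjoint balls $B_{2\ell}(p_j^+)$ and $B_{2\ell}(p_j^-)$. We index them by $i=(j,\pm)$, write $s_i=\pm1$ for the sign, and put $\zeta_i=\zeta(y/\ell)$ in normal coordinates at $p_i$. Note that $\int_S\zeta_i=\omega\ell^n(1+O(\ell^2))$.

For a constant $\Lambda$ to be chosen, consider
\[
\mathcal X=\big\{(f,(t_i))\ :\ \|f\|_{0;\ell}\le\Lambda,\ \ \|f\|_-\le\Lambda\ell,\ \ 1\le t_i\le\Lambda\big\}.
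\]
This set is convex, and compact for uniform convergence.

Given $(f,(t_i))\in\mathcal X$, let $v=Rf$. Fix an exponent $p$ with $n/p<\gamma$. By \eqref{eq:R}, we have $\|v\|_{C^1}+\|\kappa f\|\le C\ell^{1-n/p}$, and $v$ is bounded in $C^{1,1-n/p}$. On each ball of radius $4\ell$, subtract the affine Taylor polynomial of $v$ and apply Schauder estimates. This gives $\|\nabla^2v\|_{0;\ell}\le C\ell^{-n/p}$. So \eqref{eq:v} holds on all of $S$ for small $\ell$.

Apply Lemma \ref{lem:neck} at $p_i$, with the normal $s_i\nu$, the function $s_iv$ and the parameter $t_i$. We obtain hypersurfaces $N_i$ and functions $e_i$. With respect to $\nu$, the collar of $N_i$ has mean curvature $H(v)+s_i(t_i\zeta_i+e_i)$.

Write $H(v)=H+Jv+Q(v)$. The coefficients of the second derivatives in $H(v)$ are even in $\nabla v$. So there is a smooth tensor $c$ such that
\[
Q(v)=v\langle c,\nabla^2v\rangle+O\big(\|v\|_{C^1}^2(1+|\nabla^2v|)\big).
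\]
To estimate $\|Q(v)\|_-$, we integrate the first term by parts. We get
\begin{equation}\label{eq:Q}
\|Q(v)\|_{0;\ell}\le C\ell^{1-2\gamma}=o(1),\qquad\|Q(v)\|_-\le C\ell^{2-3\gamma}=o(\ell).
\end{equation}

The function
\[
b=H+\kappa f+\sum_is_ie_i
\]
vanishes outside $\bigcup_j\Omega_j$. For small $\ell$, both $\|b\|_{0;\ell}$ and $|\ell^{-n}\int_{\Omega_j}b|$ are bounded by a constant $C_0$ independent of $\Lambda$. Define
\[
t'_{(j,\pm)}=1+C_0\mp\frac1{2\omega\ell^n}\int_{\Omega_j}b,\qquad f'=-b-\sum_is_it_i'\zeta_i-Q(v).
\]
Then $1\le t_i'\le1+2C_0$. The function $b+\sum s_it'_i\zeta_i$ is bounded, and its mean on each cell is $O(\ell^2)$. Apply the Poincar\'e inequality to a test function on the balls $B_{10\ell}(x_j)$, which have bounded overlap. Together with \eqref{eq:Q}, this gives
\[
\|f'\|_{0;\ell}\le C_1,\qquad\|f'\|_-\le C_1\ell
\]
for small $\ell$, with $C_1$ independent of $\Lambda$.

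Fix $\Lambda\ge\max\{C_1,1+2C_0\}$, and then take $\ell$ small. The map $(f,(t_i))\mapsto(f',(t'_i))$ sends $\mathcal X$ into itself. It is continuous by Lemma \ref{lem:neck}(iii). By Schauder's theorem it has a fixed point, at which
\[
H(v)=H+f+\kappa f+Q(v)=-\sum_is_i(t_i\zeta_i+e_i).
\]
So $H(v)$ vanishes outside the annuli $\{\ell/2\le|y|\le\ell\}$ around the points $p_i$, and the collars of the $N_i$ are minimal.

Let $S'$ be the graph of $v$ over $S\setminus\bigcup_iB_\ell(p_i)$, together with the $N_i$. It is a connected sum of two-sided hypersurfaces, so it is connected and two-sided. By Lemma \ref{lem:neck}(ii) its mean curvature is smooth and supported in the sets $A$. Thus $S'$ is smooth by elliptic regularity, and (ii) holds for small $\ell$. Finally, $H=H(v)=0$ on a fixed neighbourhood of $S\setminus O$, and $\|v\|_{C^1}\to0$. Elliptic estimates give (i).
\end{proof}

\section{The construction of proper minimal hypersurfaces}\label{sec:proper}

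For open sets $V\subset U$, let $G(U,V)$ be the set of points at which some plane is reachable. It is an open subset of $U$.

\begin{lem}\label{lem:good}
The set $G=G(U,V)$ has the following properties.
\begin{enumerate}[(i)]
\item $V\subset G$, and every plane at a point of $G$ is reachable.
\item If $D$ is a compact minimal hypersurface in $U$ whose boundary is non-empty and lies in $G$, then $D$ lies in $G$.
\item Let $x\in\cZ:=U\setminus G$, and let $f$ be as in Lemma \ref{lem:disc}. Then $f|_\cZ$ does not have a local maximum at $x$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Doubling a small minimal disc shows that every plane at a point of $V$ is reachable.

Now let $(x,P_0)$ be reachable, by means of a $(U,V)$-hypersurface $\Gamma$, and let $P\neq P_0$ be another hyperplane at $x$. Use normal coordinates at $x$ in which $P_0$ is horizontal. By openness there is $\eta>0$ such that every plane of slope less than $\eta$, at a point within distance $\eta$ of $x$, is reachable. Take a Euclidean catenoid with vertical axis which is tangent to $P$ at the origin. Its two ends are graphs of functions $u$ with $|u|/r+|\nabla u|\to0$. So we can fix $T$ so large that both ends, cut off to zero in $\{T\le r\le2T\}$, have slope less than $\eta/2$ there.

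Dilate the coordinates by $1/\rho$. As $\rho\to0$, the metric converges smoothly to the Euclidean one, and a neighbourhood of the marked point of $\Gamma$ converges to $P_0$. Apply Lemma \ref{lem:deform} to the double of the part $\{r\le3T\}$ of the catenoid, with $O$ in the modified region. It gives a small perturbation of this part which is minimal for the dilated metric and still tangent to $P$ at the origin. In $\{T\le r\le2T\}$, interpolate between its two ends and two copies of $\Gamma$.

For small $\rho$ we obtain a closed hypersurface in $U$ which is tangent to $(x,P)$ and minimal near that point. Its mean curvature is supported in the two transition annuli and in $V$. All its tangent planes near these sets are reachable. Proposition \ref{prop:glue} turns it into a $(U,V)$-hypersurface which shows that $(x,P)$ is reachable.

(ii) Let $q$ be an interior point of $D$. Double $D$, modifying it only in a neighbourhood of $\partial D$ which lies in $G$ and is away from $q$. By (i) and Proposition \ref{prop:glue}, the tangent plane at $q$ is reachable.

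(iii) Otherwise Lemma \ref{lem:disc} gives a minimal disc in $U$ through $x$ with boundary in $G$. This contradicts (ii).
\end{proof}

\begin{prop}\label{prop:exhaustion}
Let $M$ be complete. For $j\ge0$, let $U_j,V_j$ be open sets with
\[
V_{j+1}\subset U_j,\qquad V_j\subset G(U_j,V_{j+1}).
\]
Suppose that each compact set meets only finitely many $U_j$. Then every compact minimal hypersurface $D$ whose boundary is non-empty and lies in $V_0$ can be approximated by proper hypersurfaces.
\end{prop}

\begin{proof}
Let $D'$ and $q$ be given. Enlarging $D'$, we may assume that it is connected. We construct closed hypersurfaces $S_j$ and non-empty, smoothly bounded open sets $O_j\subset S_j$. Each $O_j$ contains the support of the mean curvature of $S_j$, and $\overline O_j$ lies in $V_j$.

Let $S_0$ be the double of $D$, and let $O_0$ be a small neighbourhood of the modified region, with closure disjoint from $D'$. Given $(S_j,O_j)$, all tangent planes on $\overline O_j$ are reachable for the pair $(U_j,V_{j+1})$, by Lemma \ref{lem:good}(i). Let $S_{j+1}$ be given by Proposition \ref{prop:glue}. Identify $\Sigma_j=S_j\setminus O_j$ with its graph in $S_{j+1}$, and choose $O_{j+1}$ with closure disjoint from $\Sigma_j$. Then $\Sigma_j$ is contained in the interior of $\Sigma_{j+1}$, the set $\Sigma_{j+1}\setminus\Sigma_j$ lies in $U_j$, and $\Sigma_{j+1}$ is minimal.

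At each step the perturbation of $\Sigma_j$ can be made arbitrarily small in $C^j$. If these perturbations decrease fast enough, the immersions converge smoothly on every $\Sigma_j$. The limit is a minimal immersion of the manifold without boundary $\Sigma=\bigcup_j\Sigma_j$. It is as close as we wish to the original immersion near $D'$, and it has the same tangent plane at $q$. We can also ensure that $\Sigma_{j+1}\setminus\Sigma_j$ stays within distance $1$ of $U_j$. Since $M$ is complete, the limit immersion is proper.

Since $S_j$ is connected and $O_j\ne\emptyset$, every component of $\Sigma_j$ has non-empty boundary. So the component of $\Sigma$ containing $q$ is contained in no $\Sigma_j$, and it is non-compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conical}]
Let $U_j=V_j=\{f>j\}$. The set $U_j\setminus G(U_j,V_{j+1})$ is relatively closed in $U_j$ and contained in $\{j<f\le j+1\}$. If it were non-empty, $f$ would attain a maximum on it, against Lemma \ref{lem:good}(iii). So Proposition \ref{prop:exhaustion} applies.

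By Lemma \ref{lem:disc}, every hyperplane at a given point of $W$ is then tangent to a non-compact proper minimal hypersurface. A proper immersion has only finitely many tangent planes at that point. Hence there are uncountably many distinct images.
\end{proof}

\section{Back to the general existence problem}\label{sec:general}

We now prove Theorem \ref{thm:alternative}. If $M$ is compact, then (a) holds by \cite{Pit81,SS81}. So let $M$ be non-compact, and assume that both (a) and (b) fail. We shall construct sets to which Proposition \ref{prop:exhaustion} applies, with $V_0=M$. We use the notation of Appendix \ref{sec:app}, and the following min-max theorem.

\begin{thm}[{Song \cite[Corollary 2.2]{Son23}; see also \cite{Gro14,Mon16}}]\label{thm:song}
Let $M^{n+1}$ be complete, with $2\le n\le6$. Suppose that $M$ contains a compact domain with smooth boundary whose mean curvature vector is non-zero and points outwards. Then $M$ contains a complete embedded minimal hypersurface of finite volume.
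\end{thm}

By the monotonicity formula, such a hypersurface is properly embedded.

Fix an exhaustion of $M$ by smooth compact domains $K_1\subset K_2\subset\cdots$, each contained in the interior of the next. Call an increasing sequence $(F_j)_{j\ge1}$ of sets of locally finite perimeter \emph{admissible} if, for every $j$,
\begin{itemize}
\item $K_j\subset F_j$ and $|M\setminus F_j|>0$;
\item $F_j$ is outward minimizing;
\item $F_j$ is minimizing in every small ball whose closure is disjoint from $K_j$.
\end{itemize}
Outside $K_j$, the set $F_j$ is bounded by a smooth minimal hypersurface. We represent $F_j$ by its support, which is closed.

\begin{lem}\label{lem:admissible}
There is an admissible sequence which is maximal, in the sense that no term can be enlarged by a set of positive measure without losing admissibility.
\end{lem}

\begin{proof}
We first show that the hulls $F_j=\widehat K_j$ are admissible. By Lemma \ref{lem:hull}, we only need to exclude that $\widehat K_j=M$. Suppose that this happens. For $i>j$, let $E_i$ minimize
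\[
P(E)+|E|/i\qquad\text{among sets with }K_j\subset E\subset K_i .
\]
Then $E_i$ is $(1/i)$-outward minimizing in the interior of $K_i$. A subsequence converges to an outward minimizing set containing $K_j$, which must be $M$. By \eqref{eq:density}, some $E_i$ contains $K_{j+1}$. For this set the inner constraint is inactive.

The boundary of $E_i$ is smooth away from $\partial K_i$, and it is $C^{1,1}$ by the regularity theory for the obstacle problem (see \cite{BK74} and \cite[Section 1]{HI01}). Inward variations are allowed everywhere. So the mean curvature vector points outwards and has length at least $1/i$ almost everywhere. Write $\partial E_i$ as a $C^{1,1}$ graph over a nearby smooth hypersurface, and mollify. The mean curvature is affine in the second derivatives, so we get a smooth domain as in Theorem \ref{thm:song}. This gives (a), a contradiction.

Next, let $(F_j)$ be any admissible sequence. If $\spt(M\setminus F_j)$ were disjoint from $K_j$, then $\partial F_j$ would be a non-empty, properly embedded, two-sided minimal hypersurface. It would be stable, since $F_j$ is outward minimizing, and this gives (b). So $\spt(M\setminus F_j)$ meets $K_j$. By \eqref{eq:density},
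\[
|K_{j+1}\setminus F_j|\ge c_j>0,
\]
where $c_j$ does not depend on the sequence. Hence admissible sequences form a compact class under termwise $L^1_{\rm loc}$ convergence. Let $\mu$ be a probability measure with positive continuous density. A maximizer of $\sum_j2^{-j}\mu(F_j)$ is maximal.
\end{proof}

The next lemma says that the complement of $G(U,V)$ lies inside the solutions of the Plateau problem. It rests on property (ii) of Lemma \ref{lem:good}. Property (iii) alone, which is the maximum principle studied by White \cite{Whi16}, would not suffice.

\begin{lem}\label{lem:barrier}
Let $V\subset U$ be open and $\cZ=U\setminus G(U,V)$. If $B$ is a small ball with $\overline B\subset U$, then
\[
\cZ\cap B\subset\spt E(\cZ\cap\partial B).
\]
Moreover, $\cZ$ has positive measure in every neighbourhood of each of its points.
\end{lem}

\begin{proof}
Let $A_k\subset\partial B$ be smooth compact domains which decrease to $\cZ\cap\partial B$ and contain it in their interiors. Let $E_k=E(A_k)$ and $\Sigma=\partial E_k\cap B$.

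The smooth minimal hypersurface $\Sigma$ accumulates on $\partial B$ only along $\partial A_k$, which lies in the open set $G(U,V)$. Cut $\Sigma$ along a slightly smaller concentric sphere, transverse to it. The outer part lies in $G(U,V)$. Each component of the inner part is compact and two-sided, and has non-empty boundary because $B$ is small. By Lemma \ref{lem:good}(ii), $\Sigma$ is disjoint from $\cZ$.

Consider $\cZ'=(\cZ\cap B)\setminus\spt E_k$. It is open and closed in $\cZ\cap B$. It does not approach $\partial B$, since $E_k$ contains a relative neighbourhood of the interior of $A_k$. So it is compact.

Suppose that $\cZ'$ is non-empty, and take a point of it farthest from the centre of $B$. If this point is not the centre, the squared distance from the centre contradicts Lemma \ref{lem:good}(iii). If it is the centre, it is an isolated point of $\cZ$, which contradicts the same statement. Hence $\cZ\cap B\subset\spt E_k$. The sets $E_k$ decrease to $E(\cZ\cap\partial B)$ and satisfy uniform density estimates, so the first claim follows.

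If $B$ is centred at a point of $\cZ$, it follows that $E(\cZ\cap\partial B)$ has positive measure. Therefore $\mathcal H^n(\cZ\cap\partial B)>0$. Integrating over the radius gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alternative}]
Let $(F_j)$ be given by Lemma \ref{lem:admissible}, and put $K_0=F_0=\emptyset$. For $j\ge0$ set
\[
U_j=M\setminus K_j,\qquad V_j=M\setminus F_j,\qquad\cZ_j=U_j\setminus G(U_j,V_{j+1}).
\]
By Proposition \ref{prop:exhaustion} and Lemma \ref{lem:disc}, it suffices to prove that $\cZ_j\subset F_j$ for every $j$.

By Lemma \ref{lem:good}(i), we have $\cZ_j\subset F_{j+1}$. So the hull $F$ of $F_j\cup\cZ_j$ satisfies $F_j\subset F\subset F_{j+1}$.

We claim that $F$ is minimizing in every small ball $B$ with $\overline B\subset U_j$. For almost every concentric ball $B'\subset B$, the set $F\cap\partial B'$ contains $F_j\cap\partial B'$ and $\cZ_j\cap\partial B'$, up to $\mathcal H^n$-null sets. Since $F_j$ is minimizing in $B$, and $E(\cdot)$ is monotone,
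\[
F_j\cap B'\subset E(F_j\cap\partial B')\subset E(F\cap\partial B').
\]
By Lemma \ref{lem:barrier}, up to a null set,
\[
\cZ_j\cap B'\subset E(\cZ_j\cap\partial B')\subset E(F\cap\partial B').
\]
The claim now follows from Lemma \ref{lem:hull}.

If $j\ge1$, replacing $F_j$ by $F$ gives an admissible sequence. By maximality, $|F\setminus F_j|=0$.

If $j=0$, then $F$ is outward minimizing, is minimizing in all small balls, and is contained in $F_1$. If $|F|>0$, its boundary would satisfy (b). So again $|F\setminus F_0|=0$.

In both cases $\cZ_j\setminus F_j$ is a null set. It is relatively open in $\cZ_j$, so it is empty by Lemma \ref{lem:barrier}. Thus (c) holds.
\end{proof}

\appendix

\section{Sets of finite perimeter}\label{sec:app}

We recall some standard facts, for which we refer to \cite{Giu84,Sim83} and \cite[Section 1]{HI01}. Sets are identified up to null sets. The support $\spt E$ consists of the points all of whose neighbourhoods meet $E$ in positive measure. The perimeter satisfies
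\begin{equation}\label{eq:sub}
P(E\cap F)+P(E\cup F)\le P(E)+P(F),
\end{equation}
where all terms are computed in the same bounded open set.

\subsection{Outward minimizing sets}

Let $\tau\in[0,1]$. A set $F$ is \emph{$\tau$-outward minimizing} in an open set $W$ if
\[
P(F;W')\le P(F';W')+\tau|F'\setminus F|
\]
whenever $F\subset F'$ and $F'\setminus F\Subset W'\Subset W$. If $\tau=0$ and $W=M$, we call $F$ \emph{outward minimizing}. Comparison with $F\cup B_s(x)$ gives local perimeter bounds and the density estimate
\begin{equation}\label{eq:density}
|B_s(x)\setminus F|\ge cs^{n+1}\qquad\text{for }x\in\spt(M\setminus F)\text{ and }s\le s_0 .
\end{equation}
The constants are uniform for $x$ in a compact subset of $W$.

Suppose that $\tau_i\to0$ and that the sets $W_i$ exhaust $M$. Then any sequence of sets which are $\tau_i$-outward minimizing in $W_i$ subconverges in $L^1_{\rm loc}$ to an outward minimizing set. By \eqref{eq:sub}, outward minimizing sets are also closed under finite intersections. Hence every measurable set $T$ has a \emph{hull} $\widehat T$, the smallest outward minimizing set containing it. The hull may be all of $M$.

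\subsection{Minimizers in small balls}

Let $n\le6$. A geodesic ball $B$ is \emph{small} if the squared distance from its centre is smooth and has positive definite Hessian on $\overline B$. A set is \emph{minimizing in $B$} if no compactly supported change in $B$ lowers its perimeter. This property is preserved by $L^1$ limits. Such a set is bounded in $B$ by a smooth minimal hypersurface, and both it and its complement satisfy uniform density estimates.

For measurable $A\subset\partial B$, consider the functional
\[
P(E;B)+\int_{\partial B}|1_E-1_A|\,d\mathcal H^n .
\]
By \eqref{eq:sub} it has a largest minimizer $E(A)\subset B$, and $E(A)$ increases with $A$. Clearly $E(\emptyset)=\emptyset$. If $A_k$ decreases to $A$, then $\bigcap_kE(A_k)$ is a minimizer for $A$ which contains $E(A)$, so it equals $E(A)$.

Suppose that $A$ is a smooth domain. Since $\partial B$ is strictly convex, the maximum principle shows that $\partial E(A)\cap B$ accumulates on $\partial B$ only along $\partial A$. Moreover $E(A)$ contains a relative neighbourhood of the interior of $A$.

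\begin{lem}\label{lem:hull}
Let $F=\widehat T$, and let $B$ be a small ball. Suppose that $T\cap B'\subset E(F\cap\partial B')$ for almost every concentric ball $B'\subset B$. Then $F$ is minimizing in $B$.
\end{lem}

\begin{proof}
For almost every $B'$, both traces of $F$ on $\partial B'$ equal $A=F\cap\partial B'$. The set $F^*=(F\setminus B')\cup E(A)$ then has least perimeter among the sets which agree with $F$ outside $B'$. Since $P(F\cup F^*)\ge P(F)$, inequality \eqref{eq:sub} shows that $F\cap F^*$ has the same property.

Let $F'\supset F\cap F^*$, with bounded difference. Then
\[
P(F')\ge P(F'\cap F)\ge P(F\cap F^*).
\]
The first inequality follows from \eqref{eq:sub}, because $F$ is outward minimizing. The second holds because $F'\cap F$ agrees with $F$ outside $B'$. So $F\cap F^*$ is outward minimizing. It contains $T$, and hence it equals $F$. Thus $F$ is minimizing in almost every $B'$, and therefore in $B$.
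\end{proof}

\end{document}
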